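\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\bprf}{\noindent{\bf Proof}.\hspace{2mm}}
\newcommand{\eprf}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\case}[1]{\smallskip\noindent{\bf Case #1}.}
\newcommand{\N}{\mathsf{N}}
\newcommand{\EA}{\mathsf{EA}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\ZFm}{\mathsf{ZF}^{-}}
\newcommand{\KPM}{\mathsf{KPM}}
\newcommand{\eps}{\mathrel{\varepsilon}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\Num}{\mathrm{Num}}
\newcommand{\Ord}{\mathrm{Ord}}

\title{Hydra games for set theory and large cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give four hydra games whose rules are elementary and use no ordinal notations.
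Over elementary arithmetic, their termination is equivalent to the 1-consistency of
second-order arithmetic, of $\ZFC$, of $\ZFC$ with $n$-Mahlo cardinals, and of $\ZFC$
with $n$-subtle cardinals, respectively. The games differ in one side condition only.
\end{abstract}

\section{Introduction}\label{sect:intro}

L.~Kirby and J.~Paris \cite{KP} found a hydra game for {\sf PA}, and W.~Buchholz \cite{B87}
found one for $(\Pi^1_1\text{-CA})+\mathrm{BI}$. Following a suggestion of Buchholz \cite{B98},
T.~Arai \cite{Mahlo} reached the set theory $\KPM$ of a recursively Mahlo universe.
The lengths of his battles exhaust the provably total recursive functions of $\KPM$, and their
termination is equivalent to the 1-consistency of $\KPM$ over the elementary arithmetic $\EA$.
The rules of that game compare labels by means of the ordinal diagrams for $\KPM$.

Arai \cite{omega1} also has a game for a set theory with an uncountable regular ordinal, but its
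moves depend on truth in $L$ and are not computable. R.~Hunter \cite{Hunter} proved that the
Bashicu matrix system terminates by using $\Sigma_n$-elementary pairs of levels of $L$; a matching
lower bound is left there as an expectation. We know of no computable hydra game that has been
proved to have the strength of second-order arithmetic, or of $\ZFC$. The usual route to such a
result goes through an ordinal analysis, and none is available for $\ZFC$.

In this paper we obtain such games without ordinal analysis. Consider the following theories.
\begin{itemize}
\item $T_1=\ZFm$, that is, {\sf ZF} without Power Set, with Separation and Collection.
\item $T_2=\ZFC$.
\item $T_3=\ZFC+\{\text{there is an $n$-Mahlo cardinal}: n<\omega\}$.
\item $T_4=\ZFC+\{\text{there is an $n$-subtle cardinal}: 0<n<\omega\}$.
\end{itemize}
The theory $T_1$ and full second-order arithmetic interpret each other with the natural numbers
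preserved, cf.\,\cite[Chapter VII]{Simpson}. So the latter may replace $T_1$ in the theorem below.

An \textit{initial hydra of width $k$} is a finite rooted tree with a natural number on each node
and a word of length at most $k$ in the letters $c_0,\ldots,c_k$ on each edge.
During a battle the nodes acquire further letters. There are three moves: a limb is chopped off,
the hydra grows a copy of itself, or one limb is grafted onto another one which is attached by a
larger word. Before two words are compared, it is sometimes permitted to replace each $c_j$ by
$c_{j+1}$ in one of them. The games $G_1,\ldots,G_4$ differ only in when this is permitted.

Each position has finitely many moves. A hydra $H$ is \textit{mortal} in $G_i$ if the battles
starting from $H$ have bounded length. By K\"onig's lemma this means that no battle is infinite.
Let $F_i[H]\leq\infty$ be the supremum of these lengths, and let $H+n$ be $H$ with the number at
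its root increased by $n$.

\begin{theorem}\label{th:main}
Let $i\in\{1,2,3,4\}$.
\begin{enumerate}
\item\label{th:main1}
For every provably total recursive function $f$ of $T_i$ there is an initial hydra $H$, with a
single node, such that $f(n)<F_i[H+n]$ for all large $n$.
\item\label{th:main2}
For every $k$, $T_i$ proves that all initial hydras of width $k$ are mortal in $G_i$.
In particular $n\mapsto F_i[H+n]$ is provably total recursive in $T_i$ for each initial $H$.
\item\label{th:main3}
$\EA$ proves that the $\Pi^0_2$-sentence ``every initial hydra, of any width, is mortal in $G_i$''
is equivalent to the 1-consistency of $T_i$.
\end{enumerate}
\end{theorem}

Here 1-consistency is the statement that all provable $\Sigma^0_1$-sentences are true.
Since $\ZFm$ proves the 1-consistency of $\KPM$, a single function $n\mapsto F_1[H+n]$ already
eventually dominates all the battle-length functions in the main theorem of \cite{Mahlo}.

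Several ingredients come from earlier work. Growing and grafting are modelled on the interaction
skeletons of P.~Clairambault \cite{Clairambault}, which abstract the dialogues of game semantics,
cf.\,\cite{Coquand}. Termination is proved by the computability method of Tait and Girard
\cite{Girard}. The shift is an analogue of the upper shift of H.~Friedman, who has announced
finite games and sequences at the levels of $T_3$ and $T_4$ \cite{Friedman}. His statements say
that a game can be won or that a finite object exists, whereas ours say that every play ends.
Building set theory inside a theory of ordinals goes back to Takeuti \cite{Takeuti}.
The connection between indiscernibles and the large cardinals used here is due to
Schmerl \cite{Schmerl} and Baumgartner \cite{Baumgartner}.

The paper is arranged as follows. Section \ref{sect:game} defines the games, and
Section \ref{sect:prov} proves Theorem \ref{th:main}.\ref{th:main2}.
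In Section \ref{sect:unprov} we interpret $T_i$ in a calculus with bounded ordinal quantifiers
and associate hydras with its derivations. In Section \ref{sect:rew} a derivation is made to
direct a battle, which gives the rest of the theorem. We close with a remark on the limits of
the method.

\section{Hydra game}\label{sect:game}

Fix an integer $k\geq2$, the \textit{width}.

\begin{definition}\label{df:chart}{\rm (Charts)
A \textit{chart} is a finite partial order obtained from the chain $c_0<c_1<\cdots<c_k$ of
\textit{constants} by adding points one at a time, each \textit{directly below} a point $x$ already
present. This means that the new point is smaller than the points $y\geq x$ and incomparable
with the others.

The points below $c_0$ are \textit{low}, and the constants $c_1,\ldots,c_k$ are \textit{high}.
A \textit{word} over a chart is a sequence $w=w_1\cdots w_r$ of its points with $0\leq r\leq k$.}
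\end{definition}

\begin{definition}\label{df:hydra}{\rm (Hydras)
A \textit{hydra} is a finite rooted tree in which every node carries a natural number and a chart,
and every edge carries a pair $(w,w')$ of words of equal length. The word $w$ is over the chart of
the node nearer to the root, and $w'$ is over the chart of the other node.
A hydra is \textit{initial} if all its charts consist of the constants alone and $w=w'$ on every edge.

A \textit{limb} is a pair $(K,w')$ of a hydra $K$ and a word $w'$ over its root chart.
If an edge labelled $(w,w')$ leads from the root of $H$ to the subtree $K$, we say that
$H$ \textit{bears} the limb $(K,w')$ \textit{at} $w$.}
\end{definition}

\begin{definition}\label{df:reduct}{\rm (Reducts and shifts)
\begin{enumerate}
\item
A \textit{pattern} for words of length $r$ is a pair $\rho=(h,u)$ where $1\leq h\leq r$ and $u$ is a
sequence of at most $k$ symbols from $\{1,\ldots,r,\bullet\}\setminus\{h\}$ in which no number is
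repeated. The word $\rho(w,z)$ is obtained from $u$ by writing $w_j$ for each number $j$ and the
point $z$ for $\bullet$. It is a \textit{reduct} of $w$ if $z<w_h$, or if $\bullet$ does not occur in $u$.
\item
Suppose that every letter of $w$ is a low point or a constant other than $c_k$.
The \textit{shift} $w^+$ results from replacing each $c_j$ by $c_{j+1}$. It is \textit{permitted}
\begin{itemize}
\item in $G_1$, unless $w$ contains a high constant;
\item in $G_2$, unless $w$ contains a high constant and $c_0$;
\item in $G_3$, unless $w$ contains a high constant, $c_0$ and a low point;
\item in $G_4$, always.
\end{itemize}
\end{enumerate}}
\end{definition}

Thus a reduct is made by striking out $w_h$ and possibly other letters, rearranging the rest, and
inserting copies of one point smaller than $w_h$. The pattern records how this was done, so that
the same can be done to another word.

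Let $s=(K,w')$ and $t$ be limbs, and let $\rho=(h,u)$ be a pattern for $w'$ such that $u$ is as long
as the word of $t$. The hydra $s*_\rho t$ is obtained from $K$ as follows. If $\bullet$ occurs in $u$,
add a new point $z'$ directly below $w'_h$ to the root chart. Then let the root bear, in addition to
its old limbs, the limb $t$ at $\rho(w',z')$.

\begin{definition}\label{df:move}{\rm (Moves)
The moves of $G_i$ from a hydra $H$ are the following.
\begin{enumerate}
\item (Chop) Remove one of the limbs of $H$.
\item (Growth) If the number at the root is positive, decrease it by $1$ and call the result $H^-$.
Choose a word $w$ over the root chart. The new hydra is $H^-$ bearing the additional limb $(H^-,w)$ at $w$.
\item (Graft) Let $H$ bear $s$ at $w$ and $t$ at $v$; the two limbs may be the same.
Suppose that $v$ is a reduct $\rho(w,z)$ of $w$, or that the shift of $w$ is permitted and $v$ is a
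reduct $\rho(w^+,z)$ of $w^+$. The new hydra is $s*_\rho t$.
\end{enumerate}
A \textit{battle} is a sequence of moves.}
\end{definition}

The only hydras without a move are single nodes with the number $0$. The finitely many moves
from $H$ are computed by an elementary function, so mortality is a $\Sigma^0_1$-property.

For example, let $H$ bear $s=(K,c_0)$ at the one-letter word $c_0$. This word is a reduct of its own
shift $c_1$. Hence $s$ can be grafted onto itself. The result is $K$ with a new low point $z'$,
bearing $s$ at $z'$.

\section{Provability}\label{sect:prov}

Fix $i$ and $k$. We regard limbs as natural numbers. An \textit{ordinal word} is a sequence
$\alpha=\alpha_1\cdots\alpha_r$ of ordinals with $r\leq k$. Its reducts are defined as in
Definition \ref{df:reduct}. Passing to a reduct decreases the natural sum
$\omega^{\alpha_1}\#\cdots\#\omega^{\alpha_r}$, so the following recursion is available in $\ZFm$.

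\begin{definition}\label{df:good}{\rm
A limb $s$ is \textit{good at} $\alpha$ if its word is as long as $\alpha$, and $s*_\rho t$ is mortal
whenever $\rho(\alpha,\beta)$ is a reduct of $\alpha$ and $t$ is good at $\rho(\alpha,\beta)$.

Ordinals $\kappa_0<\cdots<\kappa_k$ are \textit{suitable} if the following holds for every word $w$
whose shift is permitted. If $\alpha$ and $\alpha^+$ are obtained from $w$ and $w^+$ by writing
$\kappa_j$ for $c_j$ and fixed ordinals below $\kappa_0$ for the low points, then every limb which is
good at $\alpha$ is good at $\alpha^+$.}
\end{definition}

\begin{lemma}\label{lem:sound}
$(\ZFm)$ If there are suitable ordinals, every initial hydra of width $k$ is mortal.
\end{lemma}
\bprf
Call $H$ \textit{sound} if there is a strictly increasing map $\iota$ from its root chart to the
ordinals, with $\iota(c_j)=\kappa_j$, such that every limb which $H$ bears at a word $w$ is good at
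$\iota(w)$. We first observe:
\begin{itemize}
\item[$(*)$] Let $H$ be sound by $\iota$, with root number $n$. If all sound hydras with root number
$n$ are mortal, then $(H,w)$ is good at $\iota(w)$ for every $w$.
\end{itemize}
Indeed, let $t$ be good at a reduct $\rho(\iota(w),\beta)$, where $\rho=(h,u)$. Send the new point of
$(H,w)*_\rho t$, if there is one, to $\beta$. This point lies directly below $w_h$, and
$\beta<\iota(w_h)$. So the extended map shows that $(H,w)*_\rho t$ is sound. Its root number is $n$.

We now show that a sound $H$ is mortal, by main induction on the root number and subsidiary induction
on the number of limbs. It suffices that every move leads to a mortal hydra.
(Chop) leads to a sound hydra with fewer limbs.
In (Growth), $H^-$ is sound, and $(H^-,w)$ is good at $\iota(w)$ by $(*)$ and the induction hypothesis.
So the new hydra is sound and has a smaller root number.
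In (Graft), $s$ is good at $\iota(w)$, and by suitability also at $\iota(w^+)$ if the shift is used.
The limb $t$ is good at $\iota(v)$, which is a reduct of that ordinal word by the pattern $\rho$.
Hence $s*_\rho t$ is mortal.

Finally every initial hydra is sound, by $(*)$ and induction on the tree.
\eprf

For a word $\alpha$ in ordinals and a symbol $\infty$, let $\alpha[\kappa]$ be the result of writing
$\kappa$ for $\infty$.

\begin{lemma}\label{lem:club}
Let $\Lambda$ be $\Ord$ (in $\ZFm$) or a regular uncountable cardinal (in $\ZFC$).
There is a closed unbounded $C\subseteq\Lambda$ with the following property. If $\kappa<\kappa'$ are in
$C$ and the ordinals in $\alpha$ are below $\kappa$, then the same limbs are good at $\alpha[\kappa]$
and at $\alpha[\kappa']$.
\end{lemma}
\bprf
Place $\infty$ above all ordinals in $\Lambda$, and define goodness at words over
$\Lambda\cup\{\infty\}$ by the clause of Definition \ref{df:good}. For $\Lambda=\Ord$ this is done in
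$k+1$ steps, according to the number $m$ of occurrences of $\infty$. A reduct of a word with $m$
occurrences either has fewer of them, or is one of set many words with $m$ occurrences and a smaller
natural sum over the remaining letters. So each step is an ordinary transfinite recursion, in which
the predicates of the earlier steps occur as defined classes.

If $s$ is not good at $\alpha$ and the lengths agree, let $b(s,\alpha)$ be the least $\beta$ occurring
in a counterexample $(\rho,\beta,t)$. Let $C$ consist of the limit ordinals $\kappa\in\Lambda$ such
that $b(s,\alpha)<\kappa$ whenever the ordinals in $\alpha$ are below $\kappa$. Then $C$ is closed and
unbounded.

For $\kappa\in C$ and such $\alpha$, a limb is good at $\alpha[\kappa]$ iff it is good at $\alpha$. This
follows by induction on $\alpha[\kappa]$. The reducts of $\alpha[\kappa]$ are the words
$\rho(\alpha,\beta)[\kappa]$ for reducts $\rho(\alpha,\beta)$ with $\beta<\kappa$, and if there is a
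counterexample at $\alpha$, there is one with $\beta<\kappa$.
\eprf

A cardinal is \textit{$0$-Mahlo} if it is strongly inaccessible, and \textit{$(n+1)$-Mahlo} if in
addition the $n$-Mahlo cardinals are stationary in it. We use the following consequence of Schmerl's
theorem \cite{Schmerl}.
\begin{quote}
Let $\Lambda$ be $k$-Mahlo, $k\geq2$. For each $\nu<\Lambda$ let $g_\nu$ be a colouring of $[\Lambda]^k$
with fewer than $\Lambda$ colours. Then there is $Y\subseteq\Lambda$ with $k+3$ elements such that
$g_\nu$ is constant on $[Y\setminus(\nu+1)]^k$ for each $\nu\in Y$.
\end{quote}
A regular uncountable cardinal $\Lambda$ is \textit{$n$-subtle} \cite{Baumgartner} if the following
holds. For every club $C\subseteq\Lambda$ and every function $S$ on $[\Lambda]^n$ with
$S(x)\subseteq\min x$, there is $Y\subseteq C$ with $n+1$ elements such that $S(x)=S(y)\cap\min x$
for all $x,y\in[Y]^n$ with $\min x\leq\min y$.

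\begin{lemma}\label{lem:suitable}
For each $k$, $T_i$ proves that there are suitable ordinals for $G_i$.
\end{lemma}
\bprf
Let $\tp_\delta(\gamma_1,\ldots,\gamma_r)$ be the set of pairs $(s,\alpha)$ such that $\alpha$ is a word
in ordinals below $\delta$ and $r$ variables, and $s$ is good at the result of writing
$\gamma_1,\ldots,\gamma_r$ for the variables. In $\ZFC$ there are at most $2^{|\delta|}$ such types for
infinite $\delta$.

\case{1} $i=1$. Let $C$ be given by Lemma \ref{lem:club} for $\Lambda=\Ord$. Any increasing sequence
from $C$ is suitable.

\case{2} $i=2$. With the same $C$, let $\kappa_0=\min C$. By the Erd\H{o}s--Rado theorem there are
$\kappa_1<\cdots<\kappa_k$ in $C$ above $\kappa_0$ with
$\tp_{\kappa_0}(\kappa_1,\ldots,\kappa_{k-1})=\tp_{\kappa_0}(\kappa_2,\ldots,\kappa_k)$.
This takes care of the words without $c_0$. Lemma \ref{lem:club} takes care of those without a
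high constant.

\case{3} $i=3$. Let $\Lambda$ be $k$-Mahlo and take $C\subseteq\Lambda$ from Lemma \ref{lem:club}.
Identify $\Lambda$ with $C$ by the increasing enumeration, and apply Schmerl's theorem to the
colourings $\tp_\nu$. We get $\kappa_{-1}<\kappa_0<\cdots<\kappa_{k+1}$ in $C$ such that for $j=-1,0$
\[
\tp_{\kappa_j}(\kappa_{j+1},\ldots,\kappa_{j+k})=\tp_{\kappa_j}(\kappa_{j+2},\ldots,\kappa_{j+k+1}).
\]
Use $j=-1$ for the words without a low point, $j=0$ for those without $c_0$, and
Lemma \ref{lem:club} for those without a high constant.

\case{4} $i=4$. Let $\Lambda$ be $k$-subtle. Code the pairs $(s,\alpha)$ injectively by ordinals below
$\Lambda$. There is a club $C$ of ordinals $\delta$ such that the code is below $\delta$ whenever the
ordinals in $\alpha$ are. Let $S(\gamma_1,\ldots,\gamma_k)$ be the set of codes of the members of
$\tp_{\gamma_1}(\gamma_1,\ldots,\gamma_k)$ if $\gamma_1\in C$, and empty otherwise. Subtlety gives
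$\kappa_0<\cdots<\kappa_k$ in $C$ with
$\tp_{\kappa_0}(\kappa_0,\ldots,\kappa_{k-1})=\tp_{\kappa_0}(\kappa_1,\ldots,\kappa_k)$.
\eprf

Theorem \ref{th:main}.\ref{th:main2} follows. The $T_i$-proofs just described are produced from $k$
by an elementary function, verifiably in $\EA$.

\section{Unprovability}\label{sect:unprov}

\subsection{A calculus of refutations}

Fix $i$ and an integer $l\geq2$. \textit{Number terms} $t,t',\ldots$ are built from variables
$m,m',\ldots$ by $0,1,+,\cdot$. \textit{Ordinal terms} $a,b,\ldots$ are the variables $x,y,z,\ldots$ and
the constants $c_0,\ldots,c_l$. There are finitely many predicate symbols $P$, each with at least one
ordinal argument. The atomic formulas are the \textit{equations} $(t=t')_a$ and the formulas
$P(\vec a,\vec t\,)$. The compound formulas are
\[
\N(B_1,\ldots,B_r)\quad(r\geq1),\qquad \N m\,B,\qquad \N x{<}a\,B,
\]
read ``none of $B_1,\ldots,B_r$ holds'', ``$B$ holds for no $m$'' and ``$B$ holds for no $x<a$''.

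The subscript of an equation has no meaning and is usually omitted. It ensures that every formula
contains a constant or a free ordinal variable. In $\N x{<}a\,B$ we require that $x$ occurs in $B$,
which can be arranged with the help of $(0=0)_x$. There are no atomic formulas $x<y$ or $x=y$ for
ordinals. Each $P$ has a \textit{definition} $\Phi_P(\vec x,\vec m)$. This is a compound formula
without constants $c_j$ whose free variables are among $\vec x,\vec m$. It may contain $P$.

A \textit{context} is a chart with the constants $c_0,\ldots,c_l$ whose other points are variables.

\begin{definition}\label{df:challenge}{\rm
\begin{enumerate}
\item
The \textit{challenges} of $\N(B_1,\ldots,B_r)$ are the $B_j$. Those of $\N m\,B(m)$ are the formulas
$B(t)$. Those of $\N x{<}a\,B(x)$ are the formulas $B(b)$ with $b<a$ in the context. The challenges of
$P(\vec a,\vec t\,)$ are those of $\Phi_P(\vec a,\vec t\,)$. An equation has none.

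The \textit{generic} challenges are defined in the same way, except that $t$ is a fresh variable, and
$b$ is a fresh variable added to the context directly below $a$.
\item
Each ordinal argument place of each $P$ is given a positive integer, its \textit{weight}.
The \textit{depth} of a formula $A$ is the nesting depth of $\N$ in it. Consider an occurrence in $A$ of
a constant $c_j$ or a free ordinal variable. Its \textit{weight} is the depth of $A$ plus the weight of
its place if it is an argument of a predicate, and the depth of $A$ plus $1$ otherwise.

The sequence $w(A)$ lists these occurrences from left to right, each repeated as often as its weight says.
\item
We require the following \textit{weight condition}. In each generic challenge of
$\Phi_P(\vec x,\vec m)$, the weights of the occurrences of $x_j$ add up to at most the weight of the
$j$-th place of $P$. The inequality is strict for at least one $j$. If $\Phi_P$ begins with
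$\N z{<}x_j$, it is strict for this $j$.
\end{enumerate}}
\end{definition}

If the shift of $w(A)$ is permitted in $G_i$, with $l$ in place of $k$ and no bound on the length,
then $A^+$ denotes $A$ with each $c_j$ replaced by $c_{j+1}$.

\begin{definition}\label{df:calculus}{\rm
A \textit{sequent} is a context together with a finite set $\Gamma$ of formulas whose free ordinal
variables belong to it. It is read ``$\Gamma$ is contradictory''. Let $e(\vec m)$ be a fixed equation
between number terms. The axioms and the only rule are as follows.
\begin{description}
\item[(Ax)] $\Gamma,A,B$, where $B$ is a challenge of $A$ or of $A^+$.
\item[(Eq)] $\Gamma,A_1,\ldots,A_r,\N(B)$, where $A_1\land\cdots\land A_r\to B$ $(r\geq0)$ is an instance
of an axiom of equality or of commutative semirings, with arbitrary subscripts.
\item[(Stop)] $\Gamma,e(\vec t\,)$.
\item[(Cut)] Let $A$ not be an equation. From the \textit{main premise} $\Gamma,A$ and the
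\textit{side premises} $\Gamma,B$, one for each generic challenge $B$ of $A$, infer $\Gamma$.
\end{description}
An \textit{$e$-refutation} is a finite derivation of the empty set in the context without variables.
The \textit{height} of a sequent in it is $0$ for (Ax) and (Stop), $1$ for (Eq), and one more than the
largest height of a premise for (Cut).}
\end{definition}

Write $\lnot B$ for $\N(B)$ and define the other connectives and quantifiers as usual. Say that
$A$ \textit{follows from} $\Gamma$ if $\Gamma,\lnot A$ is derivable. Weakening and substitution of
number terms preserve derivability and height.

Since $A$ is the only challenge of $\lnot A$, (Ax) includes $\Gamma,\lnot A,A$, and (Cut) on $\lnot A$ is
the ordinary cut rule. In general (Ax) says that $A$ contradicts each of its challenges. The rule (Cut)
with main premise $\Gamma,\lnot A,A$ says that $A$ follows from $\Gamma$ if all its generic challenges
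contradict $\Gamma$. These are the elimination and introduction rules for $\N$. So we have classical
logic, in which $\forall x{<}a$ may be instantiated by the terms below $a$ in the context, and each $P$
is equivalent to $\Phi_P$.

If $A^+$ is introduced with the second form of (Ax), we obtain $A\to A^+$. Applying this also to
$\lnot A$, we derive
\begin{equation}\tag{S}\label{eq:S}
\forall\vec x<c_0\,\bigl(A(\vec x)\leftrightarrow A^+(\vec x)\bigr)
\end{equation}
whenever $A^+$ is defined for low variables $\vec x$.

In the rest of this section we argue inside the calculus. The number $l$ is taken larger than the
indices of all other constants mentioned.

\subsection{Induction and linearity}

Transfinite induction need not be postulated. It follows by L\"ob's argument \cite{Loeb}.

\begin{lemma}\label{lem:ind}
For every formula $A(x)$, possibly with parameters, three predicates can be added so that
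$\forall x{<}a\,(\forall y{<}x\,A(y)\to A(x))\to\forall x{<}a\,A(x)$ becomes derivable.
\end{lemma}
\bprf
Replace the constants $c_j$ in $A$ by variables and let $\vec p$ list all the parameters. Define
\begin{gather*}
Q(x,\vec p):=\N y{<}x\,R(y,\vec p),\qquad \bar Q(y,\vec p):=\N(Q(y,\vec p)),\\
R(y,\vec p):=\N(\bar Q(y,\vec p),A(y,\vec p)).
\end{gather*}
Let $W$ be the length of $w(A)$. Give the first places of $Q,\bar Q,R$ the weights $W,W+1,W+2$, and all
other ordinal places the weight $W$. The weight condition holds, and
$Q(x)\leftrightarrow\forall y{<}x\,(Q(y)\to A(y))$.

Contexts are transitive, so $Q(x)$ implies $Q(y)$ for $y<x$. Hence $Q(x)$ implies $\forall y{<}x\,A(y)$.
The premise of the induction now gives $\forall x{<}a\,(Q(x)\to A(x))$. This is $Q(a)$, and therefore
$\forall x{<}a\,A(x)$.
\eprf

These three predicates are added as needed and serve no other purpose. Following Conway \cite{Conway},
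define
\[
x\preceq y:=\N z{<}x\,(y\preceq z),
\]
with weight $1$ for both places. The weight condition holds. Let $x\prec y$ mean $\lnot(y\preceq x)$,
and let $x\approx y$ mean $x\preceq y\land y\preceq x$.

A predicate $P(\vec x,\vec m)$ is \textit{defined by recursion on $x_1$} if $\Phi_P$ is $\N(\Psi)$, where
\begin{itemize}
\item the ordinal quantifiers of $\Psi$ are bounded by $x_1$ or by bound variables,
\item the ordinal arguments of $P$ in $\Psi$ are bound variables, and
\item the other predicates in $\Psi$ are $\preceq$ and predicates defined earlier by recursion.
\end{itemize}
The weights of the occurrences of $\vec x$ in $\Psi$ do not depend on the weights of $P$. So the weight
condition is met by choosing the latter large.

\begin{lemma}\label{lem:linear}
The following are derivable, with variables ranging below $c_l$.
\begin{enumerate}
\item $x\preceq x$, and $\forall z{<}x\,(z\prec x)$.
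\item $\preceq$ is transitive and total.
\item If $z\prec x$, then $\exists z'{<}x\,(z'\approx z)$.
\item Every formula built from equations, $\preceq$ and predicates defined by recursion respects $\approx$.
\end{enumerate}
\end{lemma}
\bprf
1. The two statements mean the same. If $z<x$ and $x\preceq z$, then $\lnot(z\preceq z)$ by the definition
of $x\preceq z$. So they follow by induction on $x$.

2. Call $(x,y,z)$ bad if $x\preceq y\preceq z$ and not $x\preceq z$. In that case there is $x'<x$ with
$z\preceq x'$, and $y\preceq x'$ fails since $x\preceq y$. So $(y,z,x')$ is bad. Three such steps give a
bad triple $(x',y',z')$ with $x'<x$. By induction on $x$ there is no bad triple.

For totality let $x\preceq y$ fail, so that $y\preceq x'$ for some $x'<x$. Every $z<x'$ is below $x$ and
thus $z\prec x$. This says that $x'\preceq x$. Hence $y\preceq x$.

3. There is $x'<x$ with $z\preceq x'$. Either $z\approx x'$, or $z\prec x'$ and induction on $x$ applies.

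4. This holds for equations, and for $\preceq$ by transitivity. It is preserved by connectives and number
quantifiers. It is preserved by $\N z{<}x$, because for $x\approx x'$ every $z<x$ is equivalent to some
$z'<x'$ and conversely, by 1--3. For $P$ defined by recursion we use induction on $x_1$. The occurrences of
$P$ in $\Psi$ have their first argument below $x_1$, so the induction hypothesis applies to them. The
preceding argument then applies to all subformulas of $\Psi$.
\eprf

We may therefore treat $\approx$ as equality and use ordinary first-order reasoning. The points below $c_l$
are linearly ordered by $\prec$, and every nonempty definable class of them has a least element. The
quantifier $\forall x{<}a$ ranges over the $x\prec a$, and (\ref{eq:S}) holds for all $\vec x\prec c_0$.

\subsection{Sets}

Fix a finite list of formulas $\varphi_j(x,\vec p)$ in the language $\{\in,\prec\}$, where $\varphi_0$ is
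$x=x$ and has no parameters. We are going to define a relation $\varepsilon$. Let $\psi^a$ be the result of
reading $\in$ as $\varepsilon$ in $\psi$ and bounding all quantifiers by $a$.

A \textit{code} is a tuple $\tau=(a,j,\vec p)$ with $\vec p\prec a$. It describes the class
\[
X_\tau=\{x\prec a:\varphi_j^a(x,\vec p)\}.
\]
Codes are ordered lexicographically, so every nonempty definable class of codes has a least member. A point
$z$ \textit{represents} $\tau$ if $X_\tau=\{x:x\eps z\}$. The code $\tau$ is \textit{new at} $y$ if
$a\preceq y$ and no $z\prec y$ represents it. Put
\[
x\eps y\ :\Longleftrightarrow\ x\in X_\tau\text{ for the least code $\tau$ which is new at $y$}.
\]
This is a definition by recursion on $y$. To write it in the required form, split each quantifier over codes
into cases, according to $j$ and to whether $a\prec y$ or $a$ is $y$ itself. Bound all quantifiers by $y$,
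with guards expressed by $\prec$, and let $x$ enter only through $\exists x'{<}y\,(x'\approx x\land\cdots)$.

Let $M_j$ be the structure $(\{x:x\prec c_j\},\varepsilon,\prec)$. By (\ref{eq:S}), each formula with
parameters in $M_0$ holds in $M_0$ iff it holds in $M_1$. In particular $M_0$ is nonempty.

\begin{lemma}\label{lem:sets}
The following are derivable for every $i$.
\begin{enumerate}
\item If $x\eps y$ then $x\prec y$. Distinct points have distinct classes of members.
\item Every code with $a\prec c_0$ is represented in $M_0$. The members of $c_0$ are exactly the elements of $M_0$.
\item For finitely many formulas $\psi$ and any $b\prec c_0$, there is $a$ with $b\prec a\prec c_0$ such that
$\psi^a\leftrightarrow\psi^{c_0}$ holds for all arguments $\prec a$.
\item If $\vec p\prec c_0$ and $\{x\prec c_0:\varphi_j^{c_0}(x,\vec p)\}$ is bounded below $c_0$, then it is
the class of members of an element of $M_0$.
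\end{enumerate}
\end{lemma}
\bprf
1. The first claim is immediate. It follows that no $z\prec y$ is a member of itself, so the code $(y,0)$ is
new at $y$. Thus $y$ represents a code which no $z\prec y$ represents.

2. Otherwise the least counterexample $\tau$ is the least code new at $c_0$. Then $c_0$ represents $\tau$, so
$\tau$ is represented in $M_1$. The entries of $\tau$ lie in $M_0$, and by (\ref{eq:S}) it is represented in
$M_0$, a contradiction. Consequently the least code new at $c_0$ is $(c_0,0)$.

3. With $c_1$ in place of $c_0$, the statement is witnessed by $a=c_0$. Apply (\ref{eq:S}).

4. Apply 3 to $\varphi_j$, with $a$ above $\vec p$ and above the bound. The class is $X_{(a,j,\vec p)}$, and
2 applies.
\eprf

\begin{lemma}\label{lem:ZFC}
Given finitely many axioms of $\ZFm$ if $i=1$, or of $\ZFC$ if $i\geq2$, the list $(\varphi_j)$ can be chosen
so that it is derivable that $M_0$ satisfies them.
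\end{lemma}
\bprf
Extensionality and Foundation follow from Lemma \ref{lem:sets}.1 and the least element principle. Pairing,
Union and each instance of Separation assert that a bounded class is a set. We put the defining formula on the
list and use Lemma \ref{lem:sets}.4. The same works for Choice: given a family of disjoint nonempty sets, take
the class of their $\prec$-least members.

For Collection applied to $\psi$, choose $a$ above the parameters by Lemma \ref{lem:sets}.3 for $\psi$ and
$\exists y\,\psi$. The set with code $(a,0)$ contains the required witnesses. Applied to $y=x\cup\{x\}$, the
same argument gives a set closed under successor. This set contains the $\prec$-least point, which is the empty
set. So Infinity holds.

Let $i\geq2$ and $a\prec c_0$. For Power Set it suffices, by Lemma \ref{lem:sets}.4, that the subsets of $a$ in
$M_0$ are bounded below $c_0$. Suppose that they are cofinal in $c_0$. By (\ref{eq:S}) the subsets of $a$ are
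cofinal in $c_1$, and then in $c_2$. Let $y_1$ be the least subset of $a$ with $c_1\preceq y_1\prec c_2$. By
(\ref{eq:S}) there is also a least subset $y_2$ with $c_2\preceq y_2\prec c_3$, and
$x\eps y_1\leftrightarrow x\eps y_2$ for all $x\prec c_0$. These shifts are permitted in $G_2$, since none of
them involves $c_0$ together with a high constant. All members of $a$ are $\prec c_0$. So $y_1$ and $y_2$ have
the same members, contrary to Lemma \ref{lem:sets}.1.
\eprf

\subsection{Large cardinals}

The next lemma is a theorem of $\ZFC$. It is a variant of the lower bound in \cite{Schmerl}, and we prove it
with the walks of Todor\v{c}evi\'c \cite{Todorcevic}.

Let $\mathfrak A$ be an expansion of $(V_\lambda,\in,\lhd)$ by finitely many constants, where $\lambda$ is a limit
ordinal and $\lhd$ well-orders $V_\lambda$. A sequence $\omega<x_0<\cdots<x_m<\lambda$ is \textit{diagonal} in
$\mathfrak A$ if, for all $j<m$ and $\xi\leq x_j$, any two increasing tuples of equal length from
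$x_{j+1},\ldots,x_m$ satisfy the same formulas with the parameter $\xi$.

\begin{lemma}\label{lem:walk}
$(\ZFC)$ Let $X\in V_\lambda$ be a set of ordinals, definable in $\mathfrak A$, which contains a diagonal sequence
$x_0,\ldots,x_m$ with $m\geq10^{n+1}$. Then $X\cap\delta$ is unbounded in $\delta$ for some $n$-Mahlo cardinal $\delta$.
\end{lemma}
\bprf
We use induction on $n$, for all $\mathfrak A$. Let $\theta=\sup X+1$. Take the $\lhd$-least sequence
$(C_\delta)_{0<\delta\leq\theta}$ such that $C_{\gamma+1}=\{\gamma\}$, and for limit $\delta$ the set $C_\delta$ is
club in $\delta$ and satisfies:
\begin{itemize}
\item[(a)] if $X\cap\delta$ is bounded in $\delta$, then $C_\delta$ lies above $X\cap\delta$;
\item[(b)] if $\delta>\omega$ is not inaccessible, then $C_\delta$ injects into $\mathcal P(\mu)$ for some $\mu<\min C_\delta$;
\item[(c)] if $n>0$ and $\delta$ is inaccessible but not $n$-Mahlo, then $C_\delta$ contains no $(n-1)$-Mahlo cardinal.
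\end{itemize}
For (b), use a club of order type $\mathrm{cf}(\delta)$ if $\delta$ is singular, and some $\mu<\delta$ with
$2^\mu\geq\delta$ otherwise. The conditions are compatible because they persist to tails.

The walk to $x<\theta$ is given by $\delta_0(x)=\theta$ and $\delta_{s+1}(x)=\min(C_{\delta_s(x)}\setminus x)$, as
long as $\delta_s(x)>x$. It is finite and ends at $x$. For $x<y$ let $d(x,y)$ be the largest $s$ up to which the
two walks agree. By diagonality $d(x_j,x_{j'})$ has the same value $s$ for all $1\leq j<j'\leq m$. So
$\delta=\delta_s(x_j)$ does not depend on $j\geq1$, and $\delta\geq x_m$.

For $1\leq j\leq m-2$ the walks to $x_j$ and $x_{j+1}$ both continue from $\delta$ and part there. Hence
$y_j=\min(C_\delta\setminus x_j)$ satisfies $x_j\leq y_j<x_{j+1}$. The ordinal $y_j$ is defined uniformly from $x_j$
and $x_m$. Therefore the $y_j$ with odd $j\leq m-2$ form a diagonal sequence in
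$\mathfrak A'=(\mathfrak A,x_{m-1},x_m)$.

Now $\delta>\omega$ is a limit, since $C_\delta$ has several elements. By (a) and $y_1<x_2<\delta$, the set
$X\cap\delta$ is unbounded in $\delta$. If $\delta$ were not inaccessible, the $\lhd$-least injection as in (b) would
take the same value at $y_3$ and $y_5$, by diagonality. So $\delta$ is inaccessible.

Suppose that $n>0$ and $\delta$ is not $n$-Mahlo. Apply the induction hypothesis to $\mathfrak A'$ and
$C_\delta\cap x_{m-1}$. It gives an $(n-1)$-Mahlo limit point of $C_\delta$ which is at most $x_{m-1}<\delta$. This
point belongs to $C_\delta$, contrary to (c).
\eprf

\begin{lemma}\label{lem:large}
Lemma \ref{lem:ZFC} holds for finitely many axioms of $T_i$ when $i=3,4$.
\end{lemma}
\bprf
We include among the given axioms the finitely many axioms of $\ZFC$ used below. For $i=3,4$, every formula
without free ordinal variables can be shifted. Shifting earlier statements $j$ times, we find that $M_j$ satisfies
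the chosen axioms of $\ZFC$, that $c_j$ is the set of all elements of $M_j$, and that $M_j$ is elementary in
$M_{j+1}$ for each formula. Shifting (\ref{eq:S}) itself gives:
\begin{itemize}
\item[$(\mathrm S_j)$] A formula with parameters $\prec c_j$ keeps its truth value when the indices of all its
constants are raised by one, provided that these indices exceed $j$ (for $i=3$), or are at least $j$ (for $i=4$).
\end{itemize}
Constants of index less than $j$ may be counted among the parameters. Let $\kappa_j$ be the set of ordinals of
$M_j$. It is an ordinal of $M_{j+1}$, defined there from $c_j$, and $\omega<\kappa_0<\kappa_1<\cdots$. By
elementarity it suffices to find the required cardinal in some $M_j$.

\case{1} $i=3$. Let $m=10^{n+1}$. In $M_{2m+4}$ put $X=\kappa_{2m+2}$ and $\lambda=X+\omega$. Let $\lhd$ be the
$\prec$-least well-ordering of $V_\lambda$, and $\mathfrak A=(V_\lambda,\in,\lhd,X)$. We claim that $x_j=\kappa_{2j}$
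$(j\leq m)$ is diagonal in $\mathfrak A$.

Let $\xi\leq x_j$ and $j<j_1<\cdots<j_r\leq m$. The statement $\mathfrak A\models\psi(\xi,x_{j_1},\ldots,x_{j_r})$ is
expressed by a formula, depending only on $r$, in the parameters $\psi,\xi\prec c_{2j+1}$ and the constants
\[
c_{2j_1},\ \ldots,\ c_{2j_r},\ c_{2m+2},\ c_{2m+4}.
\]
These constants arise from $c_{2j+2},c_{2j+4},\ldots,c_{2j+2r+4}$ by repeatedly raising all indices after a gap by one.
Such a step is an instance of $(\mathrm S_{2j+1})$ if all the constants move, and of $(\mathrm S_{p+1})$ if $c_p$ is the
last one that stays. So the truth value does not depend on $j_1,\ldots,j_r$. This proves the claim, and
Lemma \ref{lem:walk} gives an $n$-Mahlo cardinal.

\case{2} $i=4$. We show that $\kappa_0$ is $n$-subtle in $M_1$. If it is singular, then so is $\kappa_1$ in $M_2$. Let
$g_j\in M_{j+1}$ be the $\prec$-least cofinal map from a smaller ordinal into $\kappa_j$, for $j=0,1$. By
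$(\mathrm S_0)$, $g_1$ has the same domain and the same values as $g_0$. This is absurd. So $\kappa_0$ is regular.

Suppose that it is not $n$-subtle. Then no $\kappa_j$ is $n$-subtle in $M_{j+1}$. Let $(S_j,C_j)$ be the $\prec$-least
counterexample there, for $j\leq n+1$. By $(\mathrm S_j)$ we have $C_{j+1}\cap\kappa_j=C_j$. Hence $C_{n+1}$ is unbounded
in each of $\kappa_0,\ldots,\kappa_n$, and so contains $Y=\{\kappa_0,\ldots,\kappa_n\}$.

For $j\leq n$ and $\eta<\kappa_0$ apply $(\mathrm S_j)$ to the statement $\eta\in S_n(\kappa_0,\ldots,\kappa_{n-1})$, with
$\eta,c_0,\ldots,c_{j-1}$ as parameters and $c_j,\ldots,c_{n+1}$ as constants. We obtain
\[
S_{n+1}(Y\setminus\{\kappa_j\})\cap\kappa_0=S_n(\kappa_0,\ldots,\kappa_{n-1}).
\]
For $j\geq1$ the set $S_{n+1}(Y\setminus\{\kappa_j\})$ is contained in $\kappa_0$. Thus $Y$ is as in the definition of
subtlety for $(S_{n+1},C_{n+1})$, a contradiction.
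\eprf

\subsection{Numbers}

Write $\bar n$ for the number term $0+1+\cdots+1$ with $n$ summands $1$.

\begin{proposition}\label{prp:refutation}
Let $e$ be an equation between terms in $0,1,+,\cdot$, whose variables range over $\omega$ in $T_i$.
\begin{enumerate}
\item $\EA$ proves: if $T_i\vdash\exists\vec y\,e(\vec y)$, then there is an $e$-refutation.
\item If $T_i\vdash\forall x\exists\vec y\,e(x,\vec y)$, then there is $q\geq2$ such that for every $n$ there is an
$e(\bar n,\vec m)$-refutation with the following bounds. The number $l$ and the lengths of all $w(A)$ are at most $q$.
The heights and the sizes of all number terms are at most $q(n+1)$.
\end{enumerate}
\end{proposition}
\bprf
By Lemmas \ref{lem:ZFC} and \ref{lem:large} we can derive that the given theorem holds in $M_0$. Define by recursion on $x$
\[
\Num(x,m)\leftrightarrow(x=\emptyset\land m=0)\lor
\exists y{<}x\,\exists m'\,\bigl(x=y\cup\{y\}\land m=m'+1\land\Num(y,m')\bigr).
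\]
By induction along $\prec$, this is the graph of a function $\nu$ from the $\omega$ of $M_0$ to the number sort, with
$\nu(0)=0$ and $\nu(x+1)=\nu(x)+1$. Two further inductions, with (Eq), show that $\nu$ preserves $+$ and $\cdot$.

Hence a solution of $e$ in $M_0$ gives $\exists\vec m\,e(\vec m)$, which is contradictory by (Stop). The whole derivation
is assembled from fixed schemata by recursion on the given proof and its formulas. Its size is bounded by a fixed iterate
of the exponential function in the size of that proof. So the construction can be verified in $\EA$. This proves 1.

For 2, let $I(m)$ say that $m$ is a value of $\nu$. There are three fixed derivations, showing that $I(0)$, that $I(m)$
implies $I(m+1)$, and that $I(m)$ implies $\exists\vec m\,e(m,\vec m)$. Substitute numerals for $m$, join the results by
$n+O(1)$ cuts, and finish with (Stop). Substitution of number terms does not change $w(A)$.
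\eprf

\subsection{Hydras associated with refutations}

Fix an $e$-refutation $D$. Let the width $k$ be at least $l$ and at least the length of $w(A)$ for every formula $A$ in $D$.

A formula \textit{over a chart} has points of the chart in place of its free ordinal variables, and has no free number
variables. Its challenges and $w(A)$ are defined as before, with closed number terms. Two such formulas, possibly over
different charts, are \textit{similar} if they become identical when every occurrence of a point is replaced by a blank.

\begin{lemma}\label{lem:pattern}
Let $A$ and $A'$ be similar, and let $B$ be a challenge of $A$, with $w(A)$ and $w(B)$ of length at most $k$. Then there is a
pattern $\rho=(h,u)$ such that $w(B)$ is a reduct $\rho(w(A),z)$ of $w(A)$, and
\[
\rho(w(A'),z')=w(B')
\]
for a challenge $B'$ of $A'$ similar to $B$. Here $z'$ is a new point directly below the $h$-th letter of $w(A')$. The symbol
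$\bullet$ occurs in $u$ exactly if $B$ instantiates an ordinal quantifier. In that case the $h$-th letter is the bound of this
quantifier, and $B'$ is its instance at $z'$.
\end{lemma}
\bprf
The word $w(A)$ has one block for each occurrence of a point in $A$. An occurrence of a point in $B$ either replaces the
quantified variable or stems from an occurrence in $A$. The weights of those stemming from a given occurrence add up to at most
its weight. This holds by the weight condition if $A$ is atomic, and because the depth drops if $A$ is compound. For the same
reasons some block has a position to spare. If an ordinal quantifier is instantiated, the block of its bound has one.

Let $h$ be this position. Use $\bullet$ for the letters of $w(B)$ that replace the quantified variable, and give the remaining
letters distinct positions other than $h$ in their blocks. Similar formulas have the same blocks. So the same pattern works for
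the challenge $B'$ formed from $A'$ in the same way as $B$ from $A$, with the same index, the same number term, or the point $z'$.
\eprf

An \textit{assignment} $\sigma$ for a sequent of $D$ maps its context into a chart, preserving the strict order and the constants,
and gives a closed term to each number variable of $D$.

\begin{definition}\label{df:active}{\rm
The first two notions are defined together, by recursion on the tree.
\begin{enumerate}
\item $H$ \textit{supports} a set $\Gamma$ of formulas over its root chart if for each $A\in\Gamma$ it bears at $w(A)$ a limb
$(K,w(A'))$ such that $A'$ is similar to $A$ and $K$ asserts $A'$.
\item $K$ \textit{asserts} a formula $A'$ over its root chart if $A'$ is a true equation, or if there are a (Cut) in $D$, with
conclusion $\Gamma$ and cut formula $A$, and an assignment $\sigma$ such that $A'=A\sigma$, $K$ supports $\Gamma\sigma$, and the root
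number of $K$ is at least the height of each premise.
\item $H$ is \textit{active} at a sequent $\Gamma$ of $D$, by an assignment $\sigma$, if it supports $\Gamma\sigma$ and its root number
is at least the height of $\Gamma$.
\end{enumerate}}
\end{definition}

Cut formulas are never equations. Hence an equation is supported only if it is true. Support is not affected by changing the root
number, adding limbs, or adding a point to the root chart.

\section{Rewritings}\label{sect:rew}

\subsection{From refutations to battles}

\begin{lemma}\label{lem:step}
Let $H$ be active at a sequent $\Gamma$ of $D$ which is not a {\rm (Stop)} axiom. Then one or two moves of $G_i$ lead from $H$ to an
active hydra.
\end{lemma}
\bprf
Let $\sigma$ be the assignment.

\case{1} $\Gamma$ is the conclusion of a (Cut) on $A$. The root number is at least the height of $\Gamma$, hence positive. Apply (Growth)
with the word $w(A\sigma)$. The hydra $H^-$ supports $\Gamma\sigma$, and its root number bounds the heights of the premises. So $H^-$
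asserts $A\sigma$. The new hydra therefore supports $(\Gamma,A)\sigma$ and is active at the main premise.

\case{2} $\Gamma$ is an axiom (Ax), containing $A$ and a challenge $B$ of $A^\circ$, where $A^\circ$ is $A$ or $A^+$. Then $B\sigma$ is a
challenge of $A^\circ\sigma$. If $A^\circ=A^+$, the variables of $A$ are low and are sent to low points. So in that case the shift of
$w(A\sigma)$ is permitted, and it equals $w(A^\circ\sigma)$.

The hydra $H$ bears a limb $s=(K,w(A'))$ at $w(A\sigma)$ and a limb $t=(K_1,w(B''))$ at $w(B\sigma)$. Here $K$ asserts $A'$, which is similar
to $A\sigma$ and hence to $A^\circ\sigma$, and $K_1$ asserts $B''$, which is similar to $B\sigma$. Lemma \ref{lem:pattern}, applied to
$A^\circ\sigma$, $A'$ and $B\sigma$, gives a pattern $\rho$ and a challenge $B'$ of $A'$. The move (Graft) leads to $s*_\rho t$. This hydra is
$K$ bearing the additional limb $t$ at $w(B')$, so it supports $B'$.

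The formula $A'$ has a challenge and is thus not an equation. So there are a (Cut) with conclusion $\Gamma_0$ and cut formula $A_0$, and an
assignment $\sigma_0$, by which $K$ asserts $A'=A_0\sigma_0$. One of the side premises is $\Gamma_0,B_0$, where $B_0$ is the generic challenge
corresponding to $B'$. If $B_0$ has a fresh number variable, send it to the number term used for $B'$. If it has a fresh ordinal variable, send
it to the new point $z'$. This preserves the order, because $z'$ lies below the image of the bound. With the resulting assignment, $B_0$ becomes
$B'$ and $\Gamma_0\sigma_0$ is unchanged. The root number of $K$ bounds the height of this side premise. Hence $s*_\rho t$ is active there.

\case{3} $\Gamma$ is an axiom (Eq), containing $A_1,\ldots,A_r,\lnot B$. The equations $A_j\sigma$ are supported, hence true. So $B\sigma$ is true.
The root number is positive, and (Growth) with the word $w(B\sigma)$ gives a hydra which supports both $\lnot B\sigma$ and its challenge $B\sigma$.
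Continue as in Case 2.
\eprf

\begin{proposition}\label{prp:bound}
$\EA$ proves the following. Let $D$ be an $e$-refutation whose number terms have size at most $b$, and let $k$ be as above. Let $H$ be the initial
hydra of width $k$ with a single node, whose number is at least the height of $D$. If $H$ is mortal and $F_i[H]=\ell$, then $e$ has a solution in
natural numbers $\leq2^{b^{\ell+1}}$.
\end{proposition}
\bprf
The hydra $H$ is active at the empty end sequent, with $0$ assigned to all number variables. Iterate Lemma \ref{lem:step}. No battle has more than
$\ell$ moves, so we reach a hydra active at a (Stop) axiom, by an assignment $\sigma$. It supports an equation $e(\vec t\,)\sigma$, which is
therefore true.

A new closed term enters an assignment only in a graft, where it arises by applying an old assignment to a term of $D$. So after $r$ moves all
assigned terms have size at most $b^r$. A closed term of size $p$ has value at most $2^p$, which gives the bound.

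After $r$ moves the hydra has at most $2^r$ nodes, and each chart has at most $k+1+r$ points. Thus the hydra, together with the inferences and
assignments witnessing that it is active, is bounded by an elementary function of $D$, $H$ and $r$. So the iteration needs only bounded induction.
\eprf

We now finish the proof of Theorem \ref{th:main}. We use the theorem of Gaifman and Dimitracopoulos \cite{GD} that every $\Sigma^0_1$-formula is
equivalent in $\EA$ to a formula $\exists\vec y\,e$, with $e$ an equation in $0,1,+,\cdot$.

For Theorem \ref{th:main}.\ref{th:main3} argue in $\EA$. By Section \ref{sect:prov}, $T_i$ proves for each initial hydra that it is mortal. This is a
$\Sigma^0_1$-sentence, so it is true if $T_i$ is 1-consistent.

Conversely, assume that all initial hydras are mortal, and let $T_i$ prove a $\Sigma^0_1$-sentence. Applying the theorem just quoted to a universal
$\Sigma^0_1$-formula, we may take the sentence to be $\exists\vec y\,e(\vec y)$. Proposition \ref{prp:refutation}.1 gives an $e$-refutation, and
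Proposition \ref{prp:bound} gives a solution of $e$.

For Theorem \ref{th:main}.\ref{th:main1}, let $f$ be provably total recursive in $T_i$. Then so are
\[
f^*(n)=1+\max\{f(m):m\leq(n+1)^2\},\qquad g(n)=2^{(n+1)^{2f^*(n)+2}}.
\]
Write the graph of $g$ as $\exists\vec z\,e(x,y,\vec z)$ and take $q$ from Proposition \ref{prp:refutation}.2. Let $H$ be the single node of width $q$
with the number $0$.

Let $m$ be large and $n=\lfloor\sqrt m\rfloor$, so that $q\leq n+1$ and $q(n+1)\leq m\leq(n+1)^2$. We may assume that $\ell=F_i[H+m]$ is finite. Every
solution of $e(\bar n,y,\vec z)$ has $y=g(n)$. By Proposition \ref{prp:bound},
\[
g(n)\leq2^{(q(n+1))^{\ell+1}}\leq2^{(n+1)^{2\ell+2}}.
\]
Hence $\ell\geq f^*(n)>f(m)$. This completes the proof of Theorem \ref{th:main}.

\subsection{Linearity and the limits of the method}

At the end of \cite{Mahlo} it is asked whether the linear ordering of labels could be replaced by a partial order, and trichotomy is noted as an
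obstacle. In our games the charts are only partially ordered, and trichotomy is derived inside the calculus, in Lemma \ref{lem:linear}. The termination
proof depends on this. In Lemma \ref{lem:sound} a new point may be sent to any ordinal below its bound, so nothing more can be assumed about its position
among the old points.

The proof does not produce an ordinal notation system for any $T_i$, since goodness takes the place of an ordinal assignment. Moreover $G_4$ already permits
every shift in Definition \ref{df:reduct}, and its termination follows from cardinals compatible with $V=L$. We have not found a game of this kind with
the strength of a measurable cardinal.

\end{document}
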